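# Arithmetic quantum unique ergodicity with a rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the mass of every Hecke–Maass cusp form of eigenvalue $\lambda$ equidistributes at the rate $(\log\log\lambda/\log\lambda)^{1/2}$. This holds on the modular surface and on compact arithmetic surfaces of squarefree level, in both physical and phase space. The proof does not use measure rigidity. It rests on a quantitative ergodic theorem for the geodesic flow that is uniform over all Hecke eigenfunctions.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb R)$. Let $\Gamma$ be either $\mathrm{PSL}_2(\mathbb Z)$ or the cocompact lattice attached to an Eichler order of squarefree level in an indefinite quaternion division algebra over $\mathbb Q$. Put $X=\Gamma\backslash G$, with Haar probability measure $m$ and geodesic flow $x\mapsto xa_t$.

For a unit vector $F\in L^2(X)$ write $\mu_F=|F|^2m$. Fix a left-invariant metric on $G$, and let $\|\phi\|_{\rm Lip}$ be the sum of the sup norm and the Lipschitz constant. We regard functions on $\Gamma\backslash\mathbb H$ as functions on $X$.

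### Previous results

Rudnick and Sarnak [RS] conjectured that $\mu_f\to m$ for Maass forms $f$ of large eigenvalue. For Hecke–Maass forms this was proved by Lindenstrauss [L2], with escape of mass ruled out by Soundararajan [So]. That proof uses measure rigidity and gives no rate.

By Watson's formula [W], a rate amounts to a bound for $L(\frac12,\operatorname{ad}f\times g)$ and its Eisenstein analogue. Nelson [N] reduced the prime-level version of this subconvexity problem to its Eisenstein case, and described an obstruction to using his method in the eigenvalue aspect. In the archimedean aspect, the following quantitative results are known.

* For holomorphic forms on the modular surface there is a rate of a small power of the logarithm [HS, LMR]. The proof needs a cusp and Deligne's bound.
* For Maass forms there are power savings on average [LS] and outside a very sparse exceptional set [BTZ].
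* Rates for all Maass forms follow from unproved subconvexity or Lindelöf hypotheses [W, BHMWW, Hu].
* The weak subconvexity bound of [ST] is unconditional, but it saves too little to offset the factor $L(1,\operatorname{ad}f)^{-2}$ in Watson's formula.

To our knowledge, no unconditional rate valid for all Hecke–Maass forms was known for any $\Gamma$.

### New results

**Theorem 1.** *Let $f$ be an $L^2$-normalised Hecke–Maass cusp form on $\Gamma\backslash\mathbb H$ with eigenvalue $\lambda\ge10$. For every bounded Lipschitz function $\phi$ on $\Gamma\backslash\mathbb H$,*
$$|\mu_f(\phi)-m(\phi)|\ll_\Gamma\|\phi\|_{\rm Lip}\Big(\frac{\log\log\lambda}{\log\lambda}\Big)^{1/2}.$$
*The same bound holds for the microlocal lift of $f$ (defined in §8) and all bounded Lipschitz $\phi$ on $X$.*

We deduce this from a statement in which no eigenvalue appears. A *Hecke eigenfunction* means a nonconstant unit vector in $L^2(X)$ that is an eigenvector of all unramified Hecke operators, and is cuspidal if $\Gamma=\mathrm{PSL}_2(\mathbb Z)$.

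**Theorem 2.** *There is $C=C(\Gamma)$ such that for every Hecke eigenfunction $F$, every $\phi$ with $\|\phi\|_{\rm Lip}\le1$, and every $T\ge2$,*
$$\mu_F\Big\{x:\Big|\frac1T\int_0^T\phi(xa_t)\,dt-m(\phi)\Big|>C\sqrt{\frac{\log T}{T}}\Big\}\le\frac CT .$$

**Corollary 3.** *Let $f$ be as in Theorem 1, with $\lambda=\frac14+r^2\to\infty$.*

1. *For fixed $\varepsilon>0$, we have $\mu_f(B)\sim m(B)$ uniformly over balls $B$ with centre in a fixed compact set and radius in $[(\log\lambda)^{-1/6+\varepsilon},1]$.*
2. *If $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $g$ is a fixed Hecke–Maass cusp form with $L(\frac12,g)\ne0$, then*
$$L(\tfrac12,\operatorname{ad}f\times g)\ll_g r\,L(1,\operatorname{ad}f)^2\,\frac{\log\log r}{\log r}.$$

We do not obtain a power saving. Flow invariance is available only for times $T\ll\log\lambda$, so $(\log\lambda)^{-1/2}$ is the natural limit of the method.

### The method

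Hecke operators preserve positivity. Hence a local average $u$ of $|F|$ satisfies $u\le Zu$ pointwise, where $Z$ is an average of the operators $T_p+T_{p^2}$. This is the amplifier of [IS], and related inequalities underlie the entropy bounds of [BL].

The new step is to expand *the nonnegative function $u$* spectrally. By the large sieve, $Z$ is small except on the constants, the Eisenstein spectrum, and very few cuspidal representations.

Unlike $F$, the function $u$ varies slowly along the geodesic flow. We show that a slowly varying vector in the surviving spectrum, once localised in frequency, can detect a bias of $\phi(xa_t)$ only near three times $t$. So if a time interval is cut into many pieces, a $\mu_F$-typical orbit is biased on boundedly many of them. Iterating over scales gives square-root cancellation.

As in [N], Eisenstein series play a special role. They are treated in §6, which is not needed when $X$ is compact.

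## 2. Preliminaries

Implied constants may depend on $\Gamma$. The letter $c$ denotes small positive constants depending only on $\Gamma$, and $\|\cdot\|$ is the $L^2$ norm.

### Differential operators

Let
$$H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\quad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},$$
and declare this basis orthonormal. Put $a_t=e^{tH}$, $n^+_s=e^{sU}$ and $n^-_s=e^{sV}$. The group acts by $(gv)(x)=v(xg)$, so $Ua_t=e^{-t}a_tU$ and $Va_t=e^ta_tV$.

The Casimir operator $\Omega=-H^2+H-UV$ satisfies
$$\Omega(\Psi v)-\Psi\,\Omega v=(\Omega\Psi)v-2(H\Psi)(Hv)-(U\Psi)(Vv)-(V\Psi)(Uv).\tag{1}$$

Put $\|v\|_*^2=\|v\|^2+\|H^2v\|^2$. This norm is $a_t$-invariant and dominates $\|Hv\|$.

For $\chi\in C_c^\infty(\mathbb R)$, write $\chi(V)$ for $\chi$ applied to the self-adjoint operator $-iV$. It is an integral of the $n_s^-$ against a Schwartz function, and
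$$[H,\chi(V)]=-\chi_1(V),\qquad \chi_1(\xi)=\xi\chi'(\xi).\tag{2}$$
Thus smooth dyadic cutoffs in $V$ are uniformly bounded for $\|\cdot\|_*$.

We say that $v$ has *$V$-frequency $\eta$* if its spectral support for $-iV$ lies in $\eta/e\le|\xi|\le e\eta$. In that case $v=V\tilde v$, where $\tilde v$ is $\eta^{-1}$ times a smooth dyadic multiplier applied to $v$. Since $UV=-\Omega-H^2+H$, it follows that
$$\|Uv\|\ll\eta^{-1}(\|\Omega v\|+\|v\|_*).\tag{3}$$
The Weyl element interchanges the roles of $U$ and $V$.

### Hecke operators

Let $q$ be the reduced discriminant of the order, with $q=1$ for $\mathrm{PSL}_2(\mathbb Z)$. For $(n,q)=1$ let $T_n$ be the Hecke operator, normalised by $n^{-1/2}$. It commutes with $G$ and preserves nonnegativity. We have
$$L^2(X)=\mathbb C\oplus\bigoplus_\pi\mathcal H_\pi\oplus L^2_{\rm Eis}.$$
Here, by Jacquet–Langlands, $\pi$ runs over distinct cuspidal representations of $\mathrm{PGL}_2/\mathbb Q$ of conductor dividing $q$. The space $\mathcal H_\pi$ is $G$-stable, and $T_n$ and $\Omega$ act on it by real scalars $\lambda_\pi(n)$ and $\Omega_\pi$. Since $\lambda_\pi(p^2)=\lambda_\pi(p)^2-1$,
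$$|\lambda_\pi(p)|+|\lambda_\pi(p^2)|\ge1.\tag{4}$$

### Three standard inputs

Let $\operatorname{ht}(x)\ge1$ be the height in the cusp, with $\operatorname{ht}=1$ when $X$ is compact.

**Mixing.** The spectral gap gives, for $v,v'$ of mean zero,
$$|\langle gv,v'\rangle|\ll\|g\|^{-c}\|v\|_{W^1}\|v'\|_{W^1},\tag{5}$$
where $W^1$ is the $L^2$-Sobolev norm of order one.

**Mass in the cusp.** For $v\in\mathcal H_\pi$ and $y_0\ge1$,
$$\int_{\operatorname{ht}>y_0}|v|^2\,dm\ll y_0^{-1/3}\|v\|^2.\tag{6}$$
Indeed, by the Fourier expansion, the left side is an average over rotations of integrals
$$\int_{\mathbb R^\times}|W(y)|^2\sum_{n\le|y|/y_0}\lambda_\pi(n)^2\,\frac{dy}{y^2},$$
with $W$ a Whittaker function. Compare with $y_0=1$, using Soundararajan's uniform inequality [So]:
$$\sum_{n\le x/y_0}\lambda_\pi(n)^2\ll\frac{1+\log y_0}{\sqrt{y_0}}\sum_{n\le x}\lambda_\pi(n)^2 .$$

**Horocycles** [Bu, St]. For $\Lambda\ge1$,
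$$\frac1\Lambda\int_0^\Lambda\Psi(xn_s^+)\,ds-m(\Psi)\ll\|\Psi\|_{C^4}\Big(\frac{\operatorname{ht}(xa_{\log\Lambda})}{\Lambda}\Big)^c.\tag{7}$$

The next lemma follows Venkatesh [Ve, §3].

**Lemma 4.** *Let $m(\Psi)=0$, $\omega\in\mathbb R$, and $\Psi_{\Lambda,\omega}=\frac1\Lambda\int_0^\Lambda e^{-i\omega s}n^+_s\Psi\,ds$. For $v\in\mathcal H_\pi$,*
$$\|\Psi_{\Lambda,\omega}\,v\|\ll\Lambda^{-c}\|\Psi\|_{C^4}\|v\|.$$

*Proof.* Normalise $\|\Psi\|_{C^4}=\|v\|=1$. By (6), applied to a translate of $v$, the set where $\operatorname{ht}(xa_{\log\Lambda})>\sqrt\Lambda$ has $\mu_v$-measure $O(\Lambda^{-1/6})$. For other $x$ and $1\le D\le\Lambda$, van der Corput's inequality, (7) and (5) give
$$|\Psi_{\Lambda,\omega}(x)|^2\ll\frac D\Lambda+\frac1D\int_{-D}^D\Big|\frac1\Lambda\int_0^\Lambda(\overline\Psi\cdot n_h^+\Psi)(xn_s^+)\,ds\Big|\,dh\ll\frac D\Lambda+D^{-c}+D^8\Lambda^{-c}.$$
Take $D$ to be a small power of $\Lambda$. ∎

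## 3. Biased orbit segments

Until §8, $\phi$ is real, $m(\phi)=0$ and $\|\phi\|_{\rm Lip}\le1$. For an interval $I$ put $S_I(x)=\int_I\phi(xa_t)\,dt$.

We first prove a large deviation bound for Haar measure, by the spectral method for expander walks [Gi].

**Lemma 5.** *If $|I|\le\ell$ and $z\ge0$, then $m\{|S_I|\ge z\}\ll e^{-cz^2/\ell}$.*

*Proof.* We may assume $z\le\ell$. By Markov's inequality it suffices to show that
$$\int e^{\beta S_I}\,dm\ll e^{O(\beta^2|I|)}$$
for all sufficiently small real $\beta\neq0$.

Let $\nu$ be a smooth symmetric probability bump on the $|\beta|$-ball in $G$, viewed as an averaging operator. By (5), there is $\tau\asymp\log(1/|\beta|)$ such that $\nu a_\tau\nu$ has norm at most $1/4$ on the mean-zero subspace $L^2_0$. Also by (5), $\|S_{[0,\tau]}\|^2\ll\tau$.

Consider the operator $\mathcal L=\nu\, e^{\beta S_{[0,\tau]}}\,a_\tau\nu$ on $\mathbb C\oplus L_0^2$. Since $|\beta|\tau$ is small, its diagonal blocks have norms at most $1+O(\beta^2\tau)$ and $1/2$, and its off-diagonal blocks have norm $O(|\beta|\sqrt\tau)$. Hence $\|\mathcal L\|\le1+O(\beta^2\tau)$.

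Let $g_0,g_1,\dots$ be independent with law $\nu*\nu$, and put $\gamma_0=1$, $\gamma_{k+1}=\gamma_ka_\tau g_k$. Then
$$\mathbb E\int\exp\Big(\beta\sum_{k<n}S_{[0,\tau]}(x\gamma_k)\Big)dm(x)=\langle\mathcal L^n1,1\rangle\le e^{O(\beta^2n\tau)}.$$

The segments $\gamma_ka_{[0,\tau]}$ form a pseudo-orbit in $G$ with jumps $O(|\beta|)$. By the shadowing lemma, some orbit $ha_t$ follows it within $O(|\beta|)$, with a time shift $O(|\beta|)$ at each jump. The element $h\in G$ does not depend on $x$, and
$$\sum_{k<n}S_{[0,\tau]}(x\gamma_k)=S_{[0,n\tau]}(xh)+O(|\beta|n\tau).$$
Invariance of $m$ now gives the claim when $|I|=n\tau$. A leftover interval of length below $\tau$ costs a bounded factor. ∎

Let $B$ be a large constant, and let $T$ be large. For $0<\ell\le T$ define
$$\mathcal E_\ell=\Big\{x:\ |S_{[0,\ell]}(x)|\ge B\sqrt{\ell\log T},\ \ \max_{0\le t\le\ell}\operatorname{ht}(xa_t)\le T^6\Big\}.$$
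This set is empty unless $\ell\ge B^2\log T$, which we assume for the rest of this section. Put
$$\mathcal B_\ell=\{n_s^+n^-_{s'}a_t:\ |s|,|s'|\le e^{-\ell},\ |t|\le1\}.$$
Let $\nu_\ell$ be the probability measure on $\mathcal B_\ell$ given by a rescaled smooth product bump in $(s,s',t)$.

**Lemma 6.** *There is $\Phi\in C_c^\infty(X)$ with $0\le\Phi\le1$, $\Phi=1$ on $\mathcal E_\ell\mathcal B_\ell$, and $\|\Phi\|_{C^k}\ll_ke^{k\ell}$, such that*
$$\int_0^1\Phi(xe^{sY})\,ds\ll\kappa:=T^{7-cB^2}\tag{8}$$
*for every $x\in X$ and every nilpotent $Y$ with $|Y|\ge e^\ell$.*

*Proof.* Let $\Phi=\nu_\ell\mathbf 1_{\mathcal E_\ell\mathcal B_\ell\mathcal B_\ell}$. Only (8) needs proof.

Right multiplication by an element of $\mathcal B_\ell^{\pm1}$ changes $S_{[0,\ell]}$ by $O(1)$, and changes heights along the segment by a bounded factor. So for each $x'\in\operatorname{supp}\Phi$ there is an integer $t_0\in[0,\ell]$ such that $z=x'a_{t_0}$ satisfies
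$$\operatorname{ht}(z)\ll T^6,\qquad |S_{[-t_0,0]}(z)|,\ |S_{[0,\ell-t_0]}(z)|\ge\tfrac12B\sqrt{\ell\log T}-O(1).\tag{9}$$

Fix $t_0$. We have $xe^{sY}a_{t_0}=xa_{t_0}e^{sY'}$, where $Y'$ is nilpotent and $|Y'|\ge1$. By nilpotency, the $V$-coordinate or the $U$-coordinate of $Y_1=Y'/|Y'|$ is $\gg1$ in absolute value. Suppose it is the $V$-coordinate.

Cut the curve into $O(|Y'|)$ arcs of small constant length, and consider an arc containing a point $z$ that satisfies (9). On a small fixed cube, the map
$$(s,s',t)\mapsto ze^{sY_1}n^+_{s'}a_t$$
has Jacobian $\asymp1$ and multiplicity $O(T^6)$. Varying $s'$ and $t$ changes $S_{[0,\ell-t_0]}$ by $O(1)$. By Lemma 5, the points of the arc satisfying (9) therefore have total length
$$\ll T^6\,m\big\{|S_{[0,\ell-t_0]}|\ge\tfrac13B\sqrt{\ell\log T}\big\}\ll T^{6-cB^2}.$$

If the $U$-coordinate is the large one, use $n^-_{s'}$ and $S_{[-t_0,0]}$ instead. Summing over the arcs and over $t_0$ proves (8). ∎

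We record three consequences of (8). First, $m(\Phi)\ll\kappa$.

Second, for $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, the constant term $\Phi^{\rm ct}(g)=\int_0^1\Phi(n_s^+g)\,ds$ is $O(\kappa)$. To see this, take $Y$ to be a large integer multiple of $\operatorname{Ad}(g^{-1})U$.

Third, comparing $|v|^2$ with its average along horocycles of length $e^\ell$ gives
$$\int\Phi|v|^2\,dm\ll\kappa\|v\|^2+e^\ell\|v\|\min(\|Uv\|,\|Vv\|).\tag{10}$$

## 4. Few representations are amplified

Let $\mathcal P$ be the set of primes in $(P/2,P]$, where $P>2q$, and put
$$Z=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}(T_p+T_{p^2}).$$
This operator has norm $O(P)$. Write $Z(\pi)$ for its eigenvalue on $\mathcal H_\pi$. We use Linnik's device of taking high powers in the large sieve; compare [DK].

**Lemma 7.** *For each $K\ge2$ there is $A$ with the following property. If $T$ is large, $P=T^A$ and $\log P\le\ell\le T$, then*
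$$\#\{\pi:\ |\Omega_\pi|\le e^{3K\ell},\ |Z(\pi)|\ge T^{-2}\}\ll_Ke^\ell.$$

*Proof.* Our representations have squarefree conductor and trivial central character. So none is dihedral and no two are twists of each other. Their adjoint lifts are therefore cuspidal [GJ] and distinct [DK, appendix].

For each $\pi$ being counted, either $\Pi=\pi$ or $\Pi=\operatorname{ad}\pi$ satisfies
$$|s|\ge\frac{|\mathcal P|}{2T^2},\qquad s:=\sum_{p\in\mathcal P}\lambda_\Pi(p).$$
These $\Pi$ have analytic conductor at most $Q=e^{O(K\ell)}$. For $N\ge Q^{20}$, the large sieve of Thorner and Zaman [TZ, Theorem 1.1 and the remarks after it] gives
$$\sum_\Pi\Big|\sum_{n\le N,\,(n,q)=1}b_n\lambda_\Pi(n)\Big|^2\ll_\varepsilon N^{1+\varepsilon}\sum|b_n|^2.$$

Take $N=P^k$ with $k$ minimal, so that $k\log P\ll K\ell$. Let $b_n$ be the indicator of the products of $k$ distinct primes from $\mathcal P$. The inner sum is then the elementary symmetric polynomial $e_k$ in the numbers $\lambda_\Pi(p)$.

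Put $\sigma^2=\sum_p\lambda_\Pi(p)^2$. The bound $|\lambda_\Pi(p)|\le3p^{7/32}$ of [KS] shows that $k\sigma\le|s|/2$ when $A\ge20$ and $T$ is large. Write
$$\prod_p(1+\lambda_\Pi(p)z)=e^{sz}\sum_jc_jz^j.$$
Taking logarithms shows that $c_0=1$, $c_1=0$ and $|c_j|\le\sigma^j$. Hence
$$\Big|\frac{k!\,e_k}{s^k}-1\Big|\le\sum_{j\ge2}\Big(\frac{k\sigma}{|s|}\Big)^j\le\frac12 .$$

Since $\sum|b_n|^2\le|\mathcal P|^k/k!$, the number of $\Pi$ is
$$\ll_\varepsilon P^{k\varepsilon}\big(4kT^4P/|\mathcal P|\big)^k\le P^{k\varepsilon}T^{6k}=\exp\big(O(K\ell(\varepsilon+1/A))\big).$$
Choose $\varepsilon$ small and $A$ large in terms of $K$. ∎

## 5. Cuspidal vectors with a dominant horocycle frequency

**Proposition 8.** *Let $0<\epsilon\le1$. Let $v\in\mathcal H_\pi$ be smooth, with $V$-frequency or $U$-frequency $\eta$, where $1+|\Omega_\pi|\le\epsilon^2\eta^2$. For every $\pi'$, every $v'\in\mathcal H_{\pi'}$ and every $\Psi$ of mean zero,*
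$$|\langle\Psi v,v'\rangle|\ll\epsilon^c\,\|\Psi\|_{C^4}\|v\|_*\|v'\|.$$

*Proof.* By symmetry we treat $V$. Normalise the three norms to be $1$. Put $\theta=\epsilon^{1/4}$, which we may assume is small, and note that $\eta^{-1}\le\theta^4$.

Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\xi-j)^2=1$. Put
$$\chi_j(\xi)=\chi\big(\xi/(\theta\eta)-j\big),\qquad v_j=\chi_j(V)v,\qquad v_j'=\chi_j(V)v'.$$
Only the indices $|j|\asymp\theta^{-1}$ have $v_j\ne0$, and we restrict to these. Writing $\chi_j(V)$ as an integral of translations gives $\|[\chi_j(V),\Psi]\|\ll(\theta\eta)^{-1}$. Therefore
$$\langle\Psi v,v'\rangle=\sum_j\langle\Psi v_j,v_j'\rangle+O(\theta^2).$$

Put $\xi_j=j\theta\eta$, so that $|\xi_j|\asymp\eta$. By construction, (2) and (3),
$$\|(V-i\xi_j)v_j\|\le\theta\eta\|v_j\|,\qquad\|v_j\|_*\ll\theta^{-2}\le\theta^2\eta,\qquad\|Uv_j\|\ll\theta^2\eta.$$

Apply (1) to $v_j$ and an arbitrary function $\Psi_1$, pair with $v'_j$, and divide by $\xi_j$. With the real number $\omega_j=(\Omega_{\pi'}-\Omega_\pi)/\xi_j$, we obtain
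$$\big\langle(U\Psi_1-i\omega_j\Psi_1)v_j,v_j'\big\rangle\ll\|\Psi_1\|_{C^2}(\theta\|v_j\|+\theta^2)\|v_j'\|.$$

Take $\Psi_1=e^{-i\omega_js}n_s^+\Psi$, whose $C^2$ norm is $O((1+s)^4)$. The left side is then the $s$-derivative of $\langle\Psi_1v_j,v_j'\rangle$. Integrating and averaging over $0\le s\le\Lambda$ gives
$$\langle\Psi v_j,v_j'\rangle=\langle\Psi_{\Lambda,\omega_j}v_j,v_j'\rangle+O\big(\Lambda^5(\theta\|v_j\|+\theta^2)\|v_j'\|\big).$$

By Lemma 4 and Cauchy–Schwarz in $j$, we get $\langle\Psi v,v'\rangle\ll\Lambda^{-c}+\Lambda^5\theta$. Take $\Lambda=\theta^{-1/10}$. ∎

## 6. Eisenstein wave packets

In this section $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. Let $E_j(s)$ be the Eisenstein series attached to the function $y^se^{2ij\theta}$ in Iwasawa coordinates. Its constant term at $s=\frac12+it$ is
$$y^{1/2}\big(y^{it}+c_j(t)y^{-it}\big)e^{2ij\theta},\qquad |c_j(t)|=1.$$

For $1\le R\le J\le R^2$, let $\mathcal W(R,J)\subset L^2_{\rm Eis}$ consist of the functions
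$$w=\sum_{J\le R+|j|<eJ}\int_R^{eR}h_j(t)E_j(\tfrac12+it)\,dt .$$
For these, $\|w\|^2\asymp\sum_j\|h_j\|^2$.

**Proposition 9.** *There are absolute constants $k_0$ and $c>0$ with the following property. If $\Phi\in C_c^\infty(X)$ and $|m(\Phi)|,\|\Phi^{\rm ct}\|_\infty\ll\kappa$, then for $w\in\mathcal W(R,J)$ and $\varepsilon>0$,*
$$\int\Phi|w|^2\,dm\ll_\varepsilon\Big(\kappa+\|\Phi\|_{C^{k_0}}R^\varepsilon(J/R^2)^c\Big)\|w\|^2.$$

Below, $\sigma$ runs over the cuspidal and unitary Eisenstein representations of level one, with spectral measure $d\sigma$. All of them are tempered at infinity. Put $C_\sigma=2+|\Omega_\sigma|$. Exponents written $O(1)$ are absolute.

**Lemma 10.** *Let $\delta=1/60$ and $1\le D\le R$. For an interval $I\subset[-6R,6R]$ of length at most $2D$,*
$$\int_I|L(\tfrac12+it,\sigma)|^2\,dt\ll_\varepsilon C_\sigma^{O(1)}R^\varepsilon(D+R^{1-\delta}).$$

*Proof.* For Eisenstein $\sigma$, this follows from the asymptotic formula for $\int_0^x|\zeta(\frac12+it)|^4dt$ with error $O(x^{7/8+\varepsilon})$ [HB].

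Let $\sigma$ be cuspidal. We may enlarge $D$ so that $D\ge R^{1-\delta}$. By the approximate functional equation, it suffices to bound
$$\int\psi\Big(\frac{t-t_0}D\Big)\Big|\sum_n\frac{\lambda_\sigma(n)}{n^{1/2+it}}W\Big(\frac nN\Big)\Big|^2dt$$
for $N\le(C_\sigma R)^{1+\varepsilon}$ and $|t_0|\ll C_\sigma R$. Here $W$ is a smooth dyadic bump, and $\psi\ge0$ is a fixed Schwartz function with compactly supported Fourier transform.

Expand the square. The diagonal contributes $O(D(C_\sigma R)^\varepsilon)$. The other terms have shifts $0<|h|\ll N/D$, and each shift contributes
$$\frac DN\sum_n\lambda_\sigma(n)\lambda_\sigma(n+h)W_h(n/N),\qquad\|W_h\|_{C^{18}}\ll(C_\sigma R/D)^{18}.$$
By [BH, Theorem 1] and [KS], the sum over $n$ is $\ll C_\sigma^{O(1)}\|W_h\|_{C^{18}}N^{2/3}$. So the off-diagonal total is $\ll C_\sigma^{O(1)}R^{2/3+18\delta+\varepsilon}$, which is acceptable. ∎

Let $E=E_j(\frac12+it)$ and $E'=E_{j'}(\frac12+it')$ have parameters in the ranges defining $\mathcal W(R,J)$, with $t\ne t'$. The product $E^{\rm ct}\,\overline{(E')^{\rm ct}}$ is a linear combination of the four functions $y^{1\pm it\pm it'}e^{2i(j-j')\theta}$. Subtract from $E\overline{E'}$ the same combination of the series $E_{j-j'}(1\pm it\pm it')$, and call the result $\mathcal R$. It is a bounded function on $X$.

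**Lemma 11.** *If $\varphi$ is the normalised vector of weight $2(j'-j)$ in $\sigma$, then*
$$\Big|\int\varphi\,\mathcal R\,dm\Big|^2\ll_\varepsilon\frac{(C_\sigma R)^\varepsilon}J\,\big|L(\tfrac12+i(t-t'),\sigma)\,L(\tfrac12+i(t+t'),\sigma)\big|^2 .$$

*Proof.* If $\sigma$ is cuspidal, the subtracted series contribute nothing, and we unfold $\overline{E'}$. If $\sigma$ is Eisenstein, we unfold $\varphi$ by the regularised Rankin–Selberg method ([Za], [MV, §§4.3–4.4]).

In both cases the integral is the product of the two displayed $L$-values, normalising factors, and an archimedean Rankin–Selberg integral of unit weight vectors. The normalising factors are reciprocals of values of $\zeta$ on the $1$-line and, in the cuspidal case, $L(1,\operatorname{ad}\sigma)^{-1/2}$. They are $O((C_\sigma R)^\varepsilon)$ by [HL].

By [MV, Lemma 3.4.2], the squared modulus of the archimedean integral is a constant times the integral over $\mathrm{PGL}_2(\mathbb R)$ of the product of the three diagonal matrix coefficients. Add the same nonnegative expression with the induced representation twisted by $\operatorname{sgn}\det$. This cancels the non-identity component, so it suffices to bound the integral over $G$.

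The coefficient of $\varphi$ at $a_u$ is $O((1+u)e^{-u/2})$ for $u\geq 0$, uniformly in the weight [CHH]. Let $\psi_1(u)$ and $\psi_2(u)$ be the other two coefficients. It remains to show that
$$\int_0^\infty(1+u)e^{-u/2}|\psi_1(u)\psi_2(u)|\sinh u\,du\ll\frac{\log^2(2J)}J.\tag{11}$$

The Casimir equation says that $z(u)=\psi_1(u)\sqrt{\sinh u}$ solves $z''+Qz=0$, where
$$Q(u)=t^2+\frac1{4\sinh^2u}+\frac{j^2}{\cosh^2(u/2)}\gg(R+Je^{-u/2})^2 .$$
The Liouville–Green energy $M=Q^{1/2}|z|^2+Q^{-1}|(Q^{1/4}z)'|^2$ satisfies
$$|M'|\le Q^{-1/4}\,|(Q^{-1/4})''|\,M .$$

The coefficient of $M$ here is $O(J^{-1}u^{-2})$ on $[1/J,1]$ and $O(|Q'|Q^{-3/2})$ on $[1,\infty)$. Since $Q\ge1$ is decreasing, this coefficient has bounded integral over $[1/J,\infty)$. Also $M(1/J)\ll1$, because $|\psi_1|\le1$ and $|\psi_1'|\ll J$.

Hence $|z(u)|^2\ll(R+Je^{-u/2})^{-1}$ for $u\ge1/J$. This bound is trivial for smaller $u$. The same holds for $\psi_2$, and (11) follows. ∎

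*Proof of Proposition 9.* Put $\rho=J/R^2\in[1/R,1]$, $\gamma=\delta/2$, and $D=R\rho^{1-\gamma}\in[1,R]$.

**Step 1: localisation in $t$.** Let $\mathcal M$ be multiplication by $\Phi$, compressed to $\mathcal W(R,J)$. First-order derivatives have norm $O(J)$ on this space, so (1) gives $\|[\Omega,\mathcal M]\|\ll J\|\Phi\|_{C^2}$.

Choose a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and put $\chi_\omega=\chi(\Omega/(RD)-\omega)$. By Plancherel, $\int\chi_\omega\mathcal M\chi_\omega\,d\omega$ is the average of
$$e^{is\Omega/(RD)}\,\mathcal M\,e^{-is\Omega/(RD)}$$
against a fixed Schwartz probability density in $s$. It therefore differs from $\mathcal M$ in norm by
$$O\big(\|\Phi\|_{C^2}J/(RD)\big)=O(\|\Phi\|_{C^2}\rho^\gamma).$$
Since $\int\chi_\omega^2\,d\omega=1$, we may assume that all the $h_j$ are supported in one interval $I$ of length at most $D$.

**Step 2: constant terms.** Fix $\Phi_0\in C_c^\infty(X)$ of mean one, and put $\Psi=\Phi-m(\Phi)\Phi_0$. Replacing $\Phi$ by $\Psi$ costs $O(\kappa\|w\|^2)$, and $\Psi^{\rm ct}\ll\kappa$.

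The function $\Psi^{\rm ct}$ vanishes for large $y$, and is $O_\Psi(y^c)$ as $y\to0$ by (7). So the unfolding formula for $\int\Psi E_j(s)\,dm$ remains valid on $\operatorname{Re}s=1$. We obtain
$$\int\Psi|w|^2\,dm=c_0\iint\Psi^{\rm ct}|w^{\rm ct}|^2\,\frac{dy\,d\theta}{y^2}+\sum_{j,j'}\iint h_j(t)\overline{h_{j'}(t')}\,\mathcal K_{jj'}(t,t')\,dt\,dt',$$
where $c_0$ is a constant and $\mathcal K_{jj'}(t,t')=\int\Psi\,\mathcal R\,dm$. The first term is $O(\kappa\|w\|^2)$ by Plancherel for the Mellin transform.

**Step 3: the kernel.** Expand $\Psi$ spectrally; it has no constant component. Parseval and Cauchy–Schwarz give, for each fixed $n$,
$$|\mathcal K_{jj'}(t,t')|^2\ll_n\|\Psi\|_{C^{2n}}^2\int(C_\sigma+|j-j'|)^{-2n}\Big|\int\varphi\,\mathcal R\,dm\Big|^2d\sigma .$$

Insert Lemma 11 and integrate over $I\times I$ in the variables $t\pm t'$. Apply Lemma 10 in each variable, with $D$ in place of $R$ for $t-t'$. For a sufficiently large absolute $n$, Weyl's law gives
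$$\iint_{I\times I}|\mathcal K_{jj'}|^2\ll_\varepsilon\frac{\|\Psi\|_{C^{2n}}^2}{(1+|j-j'|)^4}\,R^\varepsilon\,\frac{D(D+R^{1-\delta})}J .$$

The last fraction equals $\rho^{1-2\gamma}+\rho^{-\gamma}R^{-\delta}$, which is at most $2\rho^\gamma$. The Hilbert–Schmidt bound in $(t,t')$ and Schur's test in $(j,j')$ complete the proof. ∎

## 7. Proof of Theorem 2

**Proposition 12.** *There is an integer $K_0=K_0(\Gamma)$ with the following property. For each integer $K\ge2$ there is $B$ such that, for all large $T$, all $0<\ell\le T/K$ and every Hecke eigenfunction $F$, the set*
$$\mathcal G=\{x:\ xa_{i\ell}\in\mathcal E_\ell\text{ for more than }K_0\text{ of the integers }0\le i<K\}$$
*satisfies $\mu_F(\mathcal G)\ll_KT^{-4}$.*

*Proof.* Implied constants in this proof may depend on $K$. Take $P=T^A$ as in Lemma 7, and require $B^2\ge A$. We may assume $\ell\ge B^2\log T$, since otherwise $\mathcal G$ is empty.

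Let $\Phi$ be as in Lemma 6, and put $\mathcal B=\mathcal B_{K\ell}$ and $\mathcal G'=\mathcal G\mathcal B$. Since $a_{-i\ell}\mathcal Ba_{i\ell}\subset\mathcal B_\ell$ for $0\le i<K$,
$$\text{at each point of }\mathcal G',\text{ more than }K_0\text{ of the functions }a_{i\ell}\Phi\text{ equal }1.\tag{12}$$

**Step 1: a positive majorant.** Define
$$u_0(x)=\Big(\frac1{\operatorname{vol}\mathcal B}\int_{\mathcal B^{-1}\mathcal B^{-1}}|F(xg)|^2\,dg\Big)^{1/2},\qquad u=\nu_{K\ell}\,u_0 .$$
For $h\in\mathcal B$ we have $h\mathcal B^{-1}\mathcal B^{-1}\supset\mathcal B^{-1}$. So $u(x)^2$ is at least the mean of $|F|^2$ over $x\mathcal B^{-1}$. By Fubini, $\mu_F(\mathcal G)\le\int_{\mathcal G'}u^2\,dm$.

Let $\lambda_F(n)$ be the Hecke eigenvalues of $F$. Minkowski's inequality gives $|\lambda_F(n)|u_0\le T_nu_0$, and the same then holds for $u$. By (4), $u\le Zu$. Thus
$$\mu_F(\mathcal G)^{1/2}\le\|\mathbf 1_{\mathcal G'}Zu\|.\tag{13}$$

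Since $\operatorname{vol}(\mathcal B\mathcal B)\ll\operatorname{vol}\mathcal B$, we have $\|u_0\|\ll1$. In the coordinates of $\mathcal B$, left translation by $a_h$ is generated by $s\partial_s-s'\partial_{s'}+\partial_t$. This vector field is unchanged when $s$ and $s'$ are rescaled. Differentiating the bump $\nu_{K\ell}$ therefore gives
$$\|u\|_*\ll1,\qquad\|Vu\|\ll e^{K\ell},\qquad\|\Omega u\|\ll e^{2K\ell}.\tag{14}$$

**Step 2: decomposition of $Zu$.** We successively remove the following parts of $Zu$, and record their contributions to (13).

* The constant part contributes $O(P\kappa^{1/2})$, because $m(\mathcal G')\ll\kappa$.
* The part with $|\Omega|>e^{3K\ell}$ contributes $O(Pe^{-\ell})$, by (14).
* The cuspidal part with $|Z(\pi)|<T^{-2}$ contributes $O(T^{-2})$.
* The part with $V$-frequencies $\gg e^{2K\ell}$ contributes $O(Pe^{-\ell})$, by (14).
* The part with $V$-frequencies $\ll e^{-2\ell}$ contributes $O(P(\kappa+e^{-\ell})^{1/2})$. This follows from (12) and (10), since $a_{-i\ell}$ only decreases $V$-frequencies.

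Split what remains into its cuspidal and Eisenstein parts. Decompose each dyadically, sharply in $\Omega$ and smoothly in $V$. This produces $O(T^2)$ pieces $w$, each with $\|w\|_*\ll P$.

Each piece has a $V$-frequency $\eta$ and spectral support in $1+|\Omega|\asymp R^2$ for some $1\le R\ll e^{2K\ell}$. An Eisenstein piece has $t\in[R,eR]$, or else $t\in[0,1]$ and $R=1$. By Lemma 7, a cuspidal piece involves only $O(e^\ell)$ representations.

**Step 3: each piece has three special times.** For a piece $w$, define $s_-\le s_0\le s_+$ by
$$e^{s_+}=\eta,\qquad s_\pm=s_0\pm\log R.$$
Put $w_s=a_{-s}w$. It has $V$-frequency $e^{s_+-s}=Re^{s_0-s}$, so by (3),
$$\|Vw_s\|\ll Pe^{s_+-s},\qquad\|Uw_s\|\ll Pe^{s-s_-}.\tag{15}$$

We claim that there is an integer $C_0$, *independent of $K$*, such that
$$\int(a_s\Phi)|w|^2\,dm=\int\Phi|w_s|^2\,dm\ll P^2T^2(\kappa+e^{-\ell})\tag{16}$$
whenever $s$ is at distance at least $C_0\ell$ from $\{s_-,s_0,s_+\}$.

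If $s\notin[s_-,s_+]$, this follows from (10) and (15) once $C_0\ge2$. So assume $s\in[s_-,s_+]$. This forces $R\ge e^{C_0\ell}$. There are three cases.

*(a) The piece is Eisenstein.* By (15),
$$\|(U-V)w_s\|\ll PR^2e^{-C_0\ell}.$$
The element $U-V$ generates the rotations. After discarding a vector of norm $O(Pe^{-C_0\ell/2})$, we may therefore assume that all weights of $w_s$ satisfy $|j|\le R^2e^{-C_0\ell/2}$.

Then $w_s$ is a sum of $O(T)$ vectors in spaces $\mathcal W(R,J)$ with $J/R^2\le2e^{-C_0\ell/2}$. Apply Proposition 9 with $\varepsilon=1/(2K)$, so that $R^\varepsilon\ll e^\ell$. For each of these vectors it gives the bound
$$O\big(P^2(\kappa+e^{(k_0+1)\ell-cC_0\ell/2})\big).$$
This proves (16) if $C_0$ is large in terms of $k_0$ and $c$.

*(b) The piece is cuspidal and $s\le s_0-C_0\ell$.* Apply Proposition 8 to each pair of components of $w_s$, with $\Psi=\Phi-m(\Phi)$ and $\epsilon\asymp e^{-C_0\ell}$. There are $O(e^\ell)$ components, and they are orthogonal for $\|\cdot\|_*$. Cauchy–Schwarz gives
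$$\int\Phi|w_s|^2\,dm\ll P^2(\kappa+e^{5\ell-cC_0\ell}).$$
This proves (16) if $C_0$ is large in terms of $c$.

*(c) The piece is cuspidal and $s\ge s_0+C_0\ell$.* Decompose $w$ smoothly by $U$-frequency. By (3), the frequencies $\gg e^\ell R^2/\eta$ contribute norm $O(Pe^{-\ell})$.

Let $\chi(U)$ be the cutoff to frequencies $\ll e^{-\ell}R^2/\eta$. Applying it to the identity $\Omega w=-UVw+(H-H^2)w$ gives
$$R^2\|\chi(U)w\|\ll e^{-\ell}R^2P+P .$$
So this part also has norm $O(Pe^{-\ell})$.

There remain $O(\ell)$ dyadic parts, each with $\|\cdot\|_*\ll P$. After applying $a_{-s}$, each has $U$-frequency
$$\gg e^{s-\ell}R^2/\eta=Re^{s-s_0-\ell}\ge Re^{(C_0-1)\ell}.$$
The argument of (b) applies to each part. This completes the proof of (16).

**Step 4: conclusion.** Put $K_0=3(2C_0+1)$. For each piece $w$, the bound (16) holds at $s=i\ell$ for all but at most $K_0$ indices $i$. By (12),
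$$\|\mathbf 1_{\mathcal G'}w\|^2\ll P^2T^2(\kappa+e^{-\ell}).$$
Summing over the pieces in (13), we find
$$\mu_F(\mathcal G)^{1/2}\ll T^{-2}+T^{A+3}\big(T^{7-cB^2}+T^{-B^2}\big)^{1/2}.$$
Choose $B$ large in terms of $A$. ∎

*Proof of Theorem 2.* We may assume that $T$ is large and that $\phi$ is real with mean zero. Take $K=4K_0^2$.

Divide $[0,T]$ into $K$ equal intervals, divide each of these in the same way, and continue until the lengths are at most $1$. This produces $O(T)$ intervals in all.

Every translate of $F$ is a Hecke eigenfunction. So (6) and Proposition 12 show that, outside a set of $\mu_F$-measure $O(1/T)$, the following both hold.

* We have $\operatorname{ht}(xa_t)\le T^6$ for $0\le t\le T$.
* In each subdivision, at most $K_0$ of the subintervals $I$ have $|S_I(x)|\ge B\sqrt{|I|\log T}$.

Fix such an $x$. Let $M(\ell)$ be the maximum of $|S_I(x)|/\sqrt\ell$ over our intervals of length $\ell$. Then
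$$M(K\ell)\le\frac{K_0M(\ell)+KB\sqrt{\log T}}{\sqrt K}=\tfrac12M(\ell)+B\sqrt{K\log T}.$$
At the smallest scale $M\le1$. Hence $M(T)\ll\sqrt{\log T}$, as required. ∎

## 8. Proof of Theorem 1 and Corollary 3

We use the standard microlocal lift [Ze, L1], keeping track of errors. Write $\lambda=\frac14+r^2$. We may assume that $r$ is large.

Put $D_\pm=H\pm\frac i2(U+V)$. The representation generated by $f$ has an orthonormal basis $(f_j)_{j\in\mathbb Z}$ with $f_0=f$ and
$$(U-V)f_j=2ij\,f_j,\qquad D_\pm f_j=(ir+\tfrac12\pm j)f_{j\pm1}.$$
The microlocal lift of $f$ is the measure $\mu_F$, where
$$F=N^{-1/2}\sum_{0\le j<N}f_j,\qquad N=\lfloor\sqrt r\rfloor .$$
The vector $F$ is a Hecke eigenfunction, and the formulas above give
$$\|(H-ir)F\|+\|UF\|+\|VF\|\ll r^{3/4}.$$
Take $v=F$ in (1) and pair with $F$. The left side vanishes, so
$$\mu_F(H\Psi)\ll r^{-1/4}\|\Psi\|_{C^2}.\tag{17}$$

Let $\phi$ be a function on $X$ with $\|\phi\|_{\rm Lip}\le1$, and put $T=\frac1{10}\log r$. Mollifying at scale $1/T$ gives a function $\phi_1$ with
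$$\|\phi-\phi_1\|_\infty\ll1/T,\qquad\|\phi_1\|_{\rm Lip}\ll1,\qquad\|\phi_1\|_{C^2}\ll T.$$
Since $\|a_t\phi_1\|_{C^2}\ll Te^{2t}$, the bound (17) yields
$$\mu_F(\phi_1)=\mu_F\Big(\frac1T\int_0^Ta_t\phi_1\,dt\Big)+O(Tr^{-1/20}).$$
By Theorem 2, the right side is $m(\phi_1)+O(\sqrt{\log T/T})$. This proves Theorem 1 for the lift.

Now suppose that $\phi$ is a function on $\Gamma\backslash\mathbb H$. Orthogonality of weights gives
$$\mu_F(\phi)=\frac1N\sum_{0\le j<N}\langle\phi f_j,f_j\rangle.$$
Integration by parts gives
$$(ir+\tfrac12+j)\big(\langle\phi f_{j+1},f_{j+1}\rangle-\langle\phi f_j,f_j\rangle\big)=-\langle(D_+\phi)f_j,f_{j+1}\rangle\ll1 .$$
Hence $\mu_F(\phi)=\mu_f(\phi)+O(r^{-1/2})$, and Theorem 1 follows. ∎

*Proof of Corollary 3.* Put $\Delta=(\log\log\lambda/\log\lambda)^{1/2}$. For a ball $B$ of radius $\rho\ge\Delta^{1/3}$, approximate $\mathbf 1_B$ from above and below by Lipschitz functions with transition width $(\Delta/\rho)^{1/2}$. Theorem 1 gives
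$$\mu_f(B)=m(B)+O\big((\rho\Delta)^{1/2}\big).$$
Since $m(B)\asymp\rho^2$, part 1 follows.

For part 2, the hypothesis $L(\frac12,g)\neq0$ forces $g$ to be even. Watson's formula [W] and Stirling's formula give
$$|\mu_f(g)|^2\asymp_g\frac{|L(\frac12,g)\,L(\frac12,\operatorname{ad}f\times g)|}{r\,L(1,\operatorname{ad}f)^2}.$$
Apply Theorem 1 with $\phi=g$. ∎
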